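\documentclass{amsart}
\usepackage{amsmath,amsfonts,latexsym,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ba}{\mathbf a}
\newcommand{\dd}{\mathrm d}

\begin{document}

\title[$t$-aspect subconvexity for $GL(3)$]{Poincar\'e series, commutators and bounds for $L$-functions:\\ $t$-aspect subconvexity for $GL(3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Hecke-Maass cusp form $\pi$ for $SL(3,\Z)$, self-dual or not, satisfies
$$
L\left(\tfrac12+it,\pi\right)\ll_{\pi,\varepsilon}(1+|t|)^{\frac{54}{91}+\varepsilon}.
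$$
The estimate is uniform in $\pi$ as long as the Langlands parameters are $O(|t|^{18/91})$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\pi$ is a Hecke-Maass cusp form for $SL(3,\Z)$ with Fourier coefficients $\lambda(m_1,m_2)$, where $\lambda(1,1)=1$, and with Langlands parameters $(\alpha_1,\alpha_2,\alpha_3)$. Put $\mu_\pi=1+\max|\alpha_i|$. The standard $L$-function
$$
L(s,\pi)=\sum_{n\geq1}\lambda(1,n)n^{-s}
$$
is entire, and its functional equation gives the convexity bound $L(\frac12+it,\pi)\ll_\varepsilon(|t|+\mu_\pi)^{3/4+\varepsilon}$. Our aim is the following estimate.

\begin{theorem}\label{mthm}
For every Hecke-Maass cusp form $\pi$ for $SL(3,\Z)$ and every real $t$,
$$
L\left(\tfrac12+it,\pi\right)\ll_{\varepsilon}(1+|t|)^{\frac{54}{91}+\varepsilon}+\mu_\pi^{3+\varepsilon}.
$$
\end{theorem}

Here $54/91=0.5934\ldots$. For a fixed general $\pi$ the convexity bound was first broken by Munshi \cite{Mu}, with the exponent $11/16$. This was lowered to $27/40$ by Aggarwal \cite{Ag} and to $5/8$ by Aggarwal, Leung and Munshi \cite{ALM}. For self-dual forms one can use the non-negativity of central values, following Li \cite{Li}. That route led to $3/5$ in the work of Lin, Nunes and Qi \cite{LNQ}, and to $4/7$ in the work of Dasgupta, Leung and Young \cite{DLY}. For fixed self-dual $\pi$ the last bound remains stronger than ours. Nelson \cite{Ne} has proved subconvexity in every degree, with a smaller saving.

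We use neither the circle method nor the Voronoi formula. We pair a vector in $\pi$ with a Poincar\'e series of the kind studied by Bump, Friedberg and Goldfeld \cite{BFG}, and apply the Cauchy inequality. This amounts to bounding a second moment over a spectral family, as Jutila \cite{Ju} did for $GL(2)$. Blomer and Buttcane \cite{BB} were the first to use the $GL(3)$ Kuznetsov formula for subconvexity, and Poisson summation is applied to its long element term in \cite{BB} and \cite{Y}. Our choice of vector is modelled on the analytic newvectors of Jana and Nelson \cite{JN}, and we use reciprocity in the same way as \cite{ALM} and \cite{DLY}.

Replacing $\pi$ by its dual if necessary, and using the convexity bound, we may suppose that $t$ is large and positive and that $\mu_\pi\leq t^{1/4}$. The approximate functional equation \cite[\S5.2]{IK} gives
\begin{equation}\label{afe}
L\left(\tfrac12+it,\pi\right)\ll 1+t^\varepsilon\sup_{N\leq t^{3/2+\varepsilon}}\frac{|S(N)|}{N^{1/2}},\qquad S(N)=\sum_n\lambda(1,n)n^{-it}V\left(\frac nN\right),
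\end{equation}
with $V$ supported in $[1,2]$ and $V^{(j)}\ll_j1$. We set
\begin{equation}\label{K}
K=\max\left\{t^{36/91},\mu_\pi^2\right\}.
\end{equation}

\begin{proposition}\label{prop}
For $t^{108/91}\leq N\leq t^{3/2+\varepsilon}$ we have $S(N)\ll t^\varepsilon N^{1/2}K^{3/2}$.
\end{proposition}

For smaller $N$ the same bound follows from Lemma~\ref{facts}(4) below. So Theorem~\ref{mthm} is a consequence of \eqref{afe} and the proposition, whose proof occupies the remaining sections.

Here is an outline, for fixed $\pi$ and $N=t^{3/2}$, with $K$ regarded as a free parameter. The test function in our Poincar\'e series is supported where the three entries below the diagonal have sizes $K^{-1}$, $K^{-1}$ and $K^{-2}$. This gives
$$
|S(N)|^2\ll K^3N(1+|\cO|),
$$
where $\cO$ comes from the long Weyl element. Put $A=t/K^2$ and $\sigma=A^2/K$. After Poisson summation and reciprocity, $|\cO|$ is essentially at most $\sigma$ times the average of
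\begin{equation}\label{sketch}
\left|\left\langle\cU\,\fm\left(\frac{u_1}{a_1},\frac{a_1\bar u_2}{a_2}\right),\ \fm\left(\frac{u_2}{a_2},\frac{a_2\bar u_1}{a_1}\right)\right\rangle\right|
\end{equation}
over $a_1,a_2\asymp A$ and $u_i\bmod a_i$. Here $\fm(\kappa,\nu)$ is the sequence $x^{-it}e(\nu x)$ on the points $x\asymp t^{1/2}$ of $\kappa+\Z$, and $\cU$ is an oscillatory integral operator with phase of size $K$. They are normalized so that the large sieve bounds the average by $O(1)$. This suffices only when $K\geq t^{2/5}$. For smaller $K$ we have to save a further factor $\sigma$, and this is the main work of the paper.

The frequency on each side of \eqref{sketch} depends only on the residue class of the other side. So we can apply van der Corput differencing to the two frequencies in turn, using $\sigma^2$ shifts for one and $\sigma^4$ for the other. We are then left to save $\sigma^4$ in an average of $|\langle\mathcal C\fm,\fm\rangle|$, where $\mathcal C$ is a commutator. Two things have been gained. First, the same vector $\fm(u/a_1,v/a_2)$ now stands on both sides, with $u$ and $v$ independent and no modular inverses left. Second, $\mathcal C$ moves points by a relative distance of only $\beta=\sigma^6/A$. Poisson summation turns the inner product into a double sum of size $\beta(t/K)^{1/2}$. A last application of the Cauchy inequality, with $a_1,a_2$ in intervals of length $A^{1/2}$, saves $A^{3/2}$ in this sum. Altogether we need $\sigma^{19/2}\leq A$, that is, $K\geq t^{36/91}$.

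We fall short of the Weyl exponent $1/2$, and a heuristic count shows why. Only about $A^{1/2}$ shifts are available, so this differencing cannot give an exponent below $45/76$. The Weyl exponent would require $K=t^{1/3}$ and $\sigma=K$. The expected size of \eqref{sketch} is $K^{-1/2}$, so one would need cancellation between different terms.

\section{Kirillov model and stationary phase method}

We write $e(z)=e^{2\pi iz}$, and $\E$ denotes an average. The letter $c$ denotes a small positive absolute constant; both $c$ and $\varepsilon$ may change from line to line. Implied constants do not depend on $\pi$. A quantity is \emph{negligible} if it is $O_C(t^{-C})$ for every $C$, and we usually omit such terms.

\subsection{A test vector}
Let $G=SL(3,\R)$, identified with $PGL(3,\R)$, and let $\Gamma=SL(3,\Z)$. Let $\cN$ be the upper unipotent subgroup, and put
$$
\psi_n(u)=e(u_{12}+nu_{23}),\qquad\psi=\psi_1,\qquad\mathsf d_n=n^{-2/3}\,\mathrm{diag}(n,n,1).
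$$
Let $V_\pi$ be the space of smooth vectors of the representation generated by $\pi$ in $L^2(\Gamma\backslash G)$. For $\varphi\in V_\pi$ let $W_\varphi(g)=\int_{\cN(\Z)\backslash\cN}\varphi(ug)\bar\psi(u)\dd u$. We embed $GL(2,\R)$ by $h\mapsto\mathrm{diag}(h,1)$, and write $\|W\|$ for the $L^2$ norm of $W$ on $GL(2,\R)$ modulo its upper unipotent subgroup. The following facts are known.

\begin{lemma}\label{facts}
\begin{enumerate}
\item $\int_{\cN(\Z)\backslash\cN}\varphi(ug)\bar\psi_n(u)\dd u=n^{-1}\overline{\lambda(1,n)}\,W_\varphi(\mathsf d_ng)$ \textup{(see \cite[Chapter 6]{G})}.
\item $\|\varphi\|^2=c_0\,\mathrm{Res}_{s=1}L(s,\pi\times\tilde\pi)\,\|W_\varphi\|^2$ with an absolute constant $c_0>0$ \textup{(see \cite{JS})}. In particular $\|W\|$ is invariant under right translation by $G$.
\item Every smooth function on $GL(2,\R)$ which transforms by $\psi$ under the upper unipotent subgroup on the left, and has compact support modulo it, is the restriction of some $W_\varphi$ \textup{(see \cite{J})}.
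\item The residue in \textup{(2)} is $O(\mu_\pi^\varepsilon)$, and $\sum_{n\leq x}|\lambda(1,n)|^2\ll x(x\mu_\pi)^\varepsilon$ \textup{(see \cite{XLi})}.
\end{enumerate}
\end{lemma}

Let $\mathcal B\subset G$ be the group of matrices
\begin{equation}\label{b}
b=\begin{pmatrix}b_1&&\\x_1&b_2&\\x_3&x_2&b_3\end{pmatrix},\qquad b_i>0.
\end{equation}
It is an open subset of $\cN\backslash G$. The invariant measure restricts to its right Haar measure $\dd b$, which is $\dd b_1\dd b_2\dd x_1\dd x_2\dd x_3$ times a smooth function of $b_1,b_2$.

\begin{lemma}\label{vector}
There is a fixed $F_0\in C_c^\infty(\R_{>0}^2\times\R^3)$ with the following property. Define
$$
F(ub)=\psi(u)F_0(b_1,b_2,Kx_1,Kx_2,K^2x_3)
$$
on $\cN\mathcal B$, and $F=0$ elsewhere. Then some $\varphi\in V_\pi$ satisfies
$$
\|\varphi\|^2\ll t^\varepsilon K^{-1},\qquad\Bigl|\int_{\cN\backslash G}F\,\overline{W_\varphi}\Bigr|\gg K^{-4}.
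$$
\end{lemma}

\begin{proof}
Fix a non-zero $\chi\geq0$ in $C_c^\infty(-1,1)$. By Lemma~\ref{facts}(3) there is $W=W_\varphi$ such that, for lower triangular $h\in GL(2,\R)$,
$$
W(h)=\chi(\log h_{11})\chi(\log h_{22})\chi(Kh_{21})
$$
if $h_{11},h_{22}>0$, and $W(h)=0$ otherwise. Then $\|W\|^2\asymp K^{-1}$, which gives the bound for $\|\varphi\|$.

Let $E_{ij}$ be the matrix units, and let $\ell$ be the action of $\mathfrak{gl}_3$ by left differentiation. Then $\ell(E_{13})W=0$, while $\ell(E_{12})$ and $\ell(E_{23})$ multiply $W$ by $-2\pi i$. The Casimir elements $\sum E_{ij}E_{ji}$ and $\sum E_{ij}E_{jk}E_{ki}$ multiply $W$ by scalars of size $O(\mu_\pi^2)=O(K)$ and $O(\mu_\pi^3)=O(K^2)$. Reorder their monomials so that the diagonal factors come first and the upper triangular factors last. Every monomial commutes with the diagonal subalgebra. Hence, apart from monomials containing $E_{13}$, the two elements are
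$$
2E_{32}E_{23}+2E_{21}E_{12}+p_0,\qquad 3E_{31}E_{12}E_{23}+p_1E_{32}E_{23}+p_2E_{21}E_{12}+p_3,
$$
where the $p_i$ are fixed polynomials in the $E_{jj}$. Also $\ell(E_{11}+E_{22}+E_{33})=0$. So $\ell(E_{32})W$, and then $\ell(E_{31})W$, can be expressed through $\ell(E_{11})$, $\ell(E_{22})$ and $\ell(E_{21})$, the last occurring at most once in each term. At lower triangular $h$ they are therefore $O(K)$ and $O(K^2)$, and they vanish off the support of the function above.

The right derivative along $E_{3j}$ at $h$ is, up to sign, the left derivative along $hE_{3j}h^{-1}$. On that support $hE_{31}h^{-1}=O(1)E_{31}$ and $hE_{32}h^{-1}=O(1)E_{32}+O(K^{-1})E_{31}$. Thus the right derivatives of $W$ along $E_{32}$ and $E_{31}$ have norms $O(K\|W\|)$ and $O(K^2\|W\|)$. It follows that $\|W(\cdot\,v)-W\|\leq\frac12\|W\|$ when $v=1+v_1E_{31}+v_2E_{32}$ with $|v_1|\leq cK^{-2}$ and $|v_2|\leq cK^{-1}$. Put
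$$
F(uhv)=\psi(u)|\det h|\,W(h)\chi(K^2v_1/c)\chi(Kv_2/c).
$$
This has the required shape, since the scaling of the $x_i$ is conjugation by a diagonal matrix. The invariant measure is $|\det h|^{-1}\dd h\,\dd v$, so the real part of $\int F\overline W$ is $\gg K^{-3}\|W\|^2$.
\end{proof}

\subsection{Stationary phase method}
As in \cite{KPY}, we call a smooth function \emph{$R$-inert}, where $R\geq1$, if its derivatives of each order $k\geq0$ are $O_k(R^k)$. We say \emph{inert} when $R=1$. A variable confined to a dyadic range is always first rescaled to size one. We use the following form of \cite[Theorems 7.7.1, 7.7.5, 7.7.6]{H}.

\begin{lemma}\label{sp}
Let $z\in\R^k$. Let $\Phi(z,p)$ be real and inert, let $w(z,p)$ be $R$-inert with bounded support, and put $\mathfrak I(p)=\int w(z,p)e(Y\Phi(z,p))\dd z$.
\begin{enumerate}
\item If $Y|\nabla_z\Phi|\geq t^\varepsilon(R+Y^{1/2})$ on the support of $w$, then $\mathfrak I$ is negligible.
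\item Suppose that $Y\geq t^\varepsilon R^2$ and that $\Phi(\cdot,p)$ has a critical point $z_0(p)$ with $|\nabla_z\Phi|\gg|z-z_0|$. Then $z_0$ is inert. For every $C$ there is $j_0$ such that
$$
\mathfrak I(p)=Y^{-k/2}e(Y\Phi(z_0,p))\sum_{0\leq j<j_0}Y^{-j}(\mathcal D_jw)(z_0,p)+O(t^{-C}),
$$
where $\mathcal D_j$ is a differential operator in $z$ of order at most $2j$ with inert coefficients.
\end{enumerate}
\end{lemma}

\section{Application of Poincar\'e series and summation formula}

\subsection{Unfolding}
Let $\mathfrak c(n)=n^{-it}V(n/N)$ and
$$
\mathcal P=\sum_n\frac{\mathfrak c(n)}n\mathcal P_n,\qquad\mathcal P_n(g)=\sum_{\gamma\in\cN(\Z)\backslash\Gamma}F(\mathsf d_n\gamma g).
$$
These functions have compact support on $\Gamma\backslash G$. Conjugation by $\mathsf d_n$ multiplies the measure on $\cN$ by $n^2$. So Lemma~\ref{facts}(1) gives $\langle\mathcal P,\varphi\rangle=S(N)\int F\overline{W_\varphi}$, and hence
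\begin{equation}\label{bessel}
|S(N)|^2\ll t^\varepsilon K^7\|\mathcal P\|^2.
\end{equation}
We write $g^*_{ij}$ for the entries of $g^{-1}$. For $\gamma\in\Gamma$ put
$$
a_1=\gamma_{21},\qquad D_1=\gamma_{31},\qquad a_2=\gamma^*_{21},\qquad D_2=\gamma^*_{31}.
$$

\begin{lemma}\label{unfold}
We have $|S(N)|^2\ll t^\varepsilon K^3N(1+|\cO|)$, where
\begin{multline*}
\cO=\frac1N\sum_{n,m}\mathfrak c(n)\overline{\mathfrak c(m)}\sum_{\substack{\gamma\in\cN(\Z)\backslash\Gamma/\cN(\Z)\\D_1D_2\neq0}}\frac{1}{|D_1D_2|}\,e\left(\frac{na_1+\gamma_{32}}{D_1}-\frac{ma_2+\gamma^*_{32}}{D_2}\right)\\
\times\cH\left(\frac{D_1}{n^{2/3}m^{1/3}},\frac{D_2}{m^{2/3}n^{1/3}}\right).
\end{multline*}
Here, for a fixed $k_0\in C_c^\infty(\R_{>0}^2\times\R^3)$,
\begin{multline}\label{H}
\cH(\delta_1,\delta_2)=\frac1{|\delta_1|}\iiint k_0(b_1,b_2,Kx_1,Kx_2,K^2\delta_1)\\
\times e\left(-\frac{x_1+x_2}{\delta_1}-\frac{b_3x_1+b_1x_2}{\delta_2}\right)\dd b_1\dd x_1\dd x_2,
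\end{multline}
with $b_2=(x_1x_2-\delta_2)/\delta_1$ and $b_3=1/(b_1b_2)$.
\end{lemma}

\begin{proof}
Let $k(g)=\int_{\mathcal B}F(gb)\overline{F(b)}\dd b$. Then $K^4k$ has the same shape as $F$, with another fixed function in place of $F_0$. Unfolding $\mathcal P_m$ gives
$$
\langle\mathcal P_n,\mathcal P_m\rangle=m^2\int_{\cN(\Z)\backslash\cN}\ \sum_{\gamma\in\cN(\Z)\backslash\Gamma}k(\mathsf d_n\gamma u\mathsf d_m^{-1})\bar\psi_m(u)\dd u.
$$
If $\gamma$ contributes, then $g=\mathsf d_n\gamma\mathsf d_m^{-1}$ lies in $\cN b\cN$ with $k(b)\neq0$. If also $D_1=0$, then $(n/m)^{1/3}a_1=g_{21}=b_{21}\ll K^{-1}$, so $a_1=0$. Likewise $D_2=0$ forces $a_2=0$. In both cases $\gamma$ normalizes
$$
\cN_1=\{u\in\cN:u_{23}=0\}.
$$
The integral over $\cN_1(\Z)\backslash\cN_1$ then vanishes unless conjugation by $\gamma$ preserves the character $e(u_{12})$, and this makes $\gamma$ upper triangular. Its diagonal is positive by the support of $k$. So the terms with $D_1D_2=0$ give $n^2k(1)\ll n^2K^{-4}$ if $n=m$, and zero otherwise.

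The other terms unfold to a sum over double cosets of $\mathcal J(\mathsf d_n\gamma\mathsf d_m^{-1})$, where
\begin{equation}\label{J}
\mathcal J(g)=\int_{\cN}k(gu)\bar\psi(u)\dd u=\int_GF(gg')\overline{F(g')}\dd g'.
\end{equation}
In the big Bruhat cell the double coset $\cN g\cN$ is determined by $\delta_1=g_{31}$ and $\delta_2=g^*_{31}$. The function
$$
\Psi(g)=\frac{g_{21}+g_{32}}{g_{31}}-\frac{g^*_{21}+g^*_{32}}{g^*_{31}}
$$
increases by $u_{12}+u_{23}$ when $g$ is multiplied by $u\in\cN$ on either side. Hence $k(gu)\bar\psi(u)=e(\Psi(g))k(b)e(-\Psi(b))$ if $gu\in\cN b$. For $b$ as in \eqref{b} we have $\delta_1=x_3$ and $\delta_2=x_1x_2-b_2x_3$, and $-\Psi(b)$ is the phase in \eqref{H}. In Bruhat coordinates the invariant measure on $\cN\backslash G$ is a constant times $|\delta_1\delta_2|\dd\delta_1\dd\delta_2\dd u$, while $\dd b_2\dd x_3=|\delta_1|^{-1}\dd\delta_1\dd\delta_2$. Comparing the two expressions for this measure, we get
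$$
\mathcal J(g)=K^{-4}e(\Psi(g))\,|\delta_1\delta_2|^{-1}\cH(\delta_1,\delta_2).
$$
Thus $\|\mathcal P\|^2\ll K^{-4}N(1+|\cO|)$, and \eqref{bessel} gives the lemma.
\end{proof}

By a smooth dyadic partition we split $\cH$ into pieces $\cH_\Delta$ on which $\delta_i$ has a fixed sign $\iota_i$ and $|\delta_i|\asymp\Delta_i$. Only $N^{-1}\ll\Delta_i\ll K^{-2}$ can occur. Let $\cO_\Delta$ be the corresponding part of $\cO$. By \eqref{J} we have $\mathcal J(g^{-1})=\overline{\mathcal J(g)}$, so we may assume that $\Delta_2\leq\Delta_1$. Proposition~\ref{prop} will follow from
\begin{equation}\label{goal}
\cO_\Delta\ll t^\varepsilon.
\end{equation}
We put $A=t^{19/91}$ and
\begin{equation}\label{params}
A_i=t\Delta_i,\qquad X=\frac{2\pi N}t,\qquad T=\frac{\Delta_1^{1/2}}{\Delta_2}=\frac{(tA_1)^{1/2}}{A_2},\qquad\sigma=\frac{A_1^{3/2}A_2}{t^{1/2}}.
\end{equation}
By \eqref{K} we have $A_2\leq A_1\ll A$ and $T\gg t^{36/91}$.

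\subsection{Applying Poisson summation}
Multiplying $\gamma$ on the left by $1+E_{23}$ adds $D_1$ to $a_1$, and leaves the other entries in the formula for $\cO$ unchanged. Multiplication on the right acts in the same way on $a_2$. So Poisson summation in $n$ and $m$ gives
\begin{equation}\label{poisson}
\cO_\Delta=\frac1N\sum_{\substack{\gamma\in\cN_1(\Z)\backslash\Gamma/\cN_1(\Z)\\D_1D_2\neq0}}\frac{\mathfrak I(\gamma)}{|D_1D_2|}\,e\left(\frac{\gamma_{32}}{D_1}-\frac{\gamma^*_{32}}{D_2}\right),
\end{equation}
where
$$
\mathfrak I(\gamma)=\iint\mathfrak c(n)\overline{\mathfrak c(m)}\,e\left(\frac{na_1}{D_1}-\frac{ma_2}{D_2}\right)\cH_\Delta\left(\frac{D_1}{n^{2/3}m^{1/3}},\frac{D_2}{m^{2/3}n^{1/3}}\right)\dd n\,\dd m.
$$
When we replace $\cH_\Delta$ by an asymptotic expression, the negligible error is discarded before this step.

The cofactor formulae give
\begin{equation}\label{cof}
D_2=a_1\gamma_{32}-D_1\gamma_{22},\qquad a_2=D_1\gamma_{23}-a_1\gamma_{33},\qquad\gamma^*_{23}=a_1\gamma_{13}-\gamma_{11}\gamma_{23},
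\end{equation}
and the same relations hold with $\gamma$ and $\gamma^{-1}$ interchanged. For $a_1a_2\neq0$ they imply the reciprocity law
\begin{equation}\label{recip}
\frac{\gamma_{32}}{D_1}-\frac{\gamma^*_{32}}{D_2}=\left(\frac{\gamma_{22}}{a_1}-\frac{\gamma^*_{22}}{a_2}\right)+\left(\frac{D_2}{a_1D_1}-\frac{D_1}{a_2D_2}\right).
\end{equation}
The group $\Z^2$ acts freely on the double cosets with given non-zero $a_1,a_2$, by
$$
\gamma\mapsto(1+k_1E_{32})\gamma(1-k_2E_{32});
$$
here we allow $D_1D_2=0$. This adds $k_i$ to $D_i/a_i$, and it adds $k_1\gamma^*_{23}/a_2-k_2\gamma_{23}/a_1$ to the first bracket in \eqref{recip}. To each orbit we attach the residues
$$
(u_1,v_1)=(D_1,\gamma_{23})\bmod a_1,\qquad(u_2,v_2)=(D_2,\gamma^*_{23})\bmod a_2.
$$

\begin{lemma}\label{cosets}
\begin{enumerate}
\item We have $(a_1,D_1)=(a_2,D_2)=:g$ and $(a_1,\gamma_{23})=(a_2,\gamma^*_{23})=:g'$. At most $g^2$ double cosets in \eqref{poisson} have given $a_1,a_2,D_1,D_2$.
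\item Fix $a_1,a_2\neq0$ and values $g,g'$ which occur, and put $f=(a_1,a_2)$. Then $g$ and $g'$ divide $f$, and $f\mid gg'$. Let $\cE_i$ be the set of pairs $(u_i,v_i)$ which occur. Then $|\cE_i|\leq|a_i|$. In $\cE_i$ each $v_i$ appears at most $f/g$ times, and each $u_i$ at most $f/g'$ times. Each element of $\cE_1\times\cE_2$ comes from at most $(g,g')$ orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
The equalities in (1) follow from \eqref{cof} and its counterpart. A double coset is determined by the last two rows of $\gamma$, taken modulo adding multiples of the first column to the other two. By \eqref{cof} each of these two columns has $g$ possibilities.

By \eqref{cof} we have $u_1v_1\equiv a_2\pmod{a_1}$. So $f=(u_1v_1,a_1)=(gg',a_1)$. For given $v_1$, the congruence has at most $(gv_1,a_1)/g=f/g$ solutions $u_1$ divisible by $g$. The count for given $u_1$ is symmetric, and $|\cE_1|\leq(|a_1|/g')(f/g)\leq|a_1|$. The same holds for $\cE_2$.

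Let $\gamma,\gamma'$ have the same residues. Changing $\gamma'$ within its orbit, we may assume that they have the same $D_1$, $D_2$, $\gamma_{23}$ and $\gamma_{23}^*$. By \eqref{cof} their last two rows differ by right multiplication by $1+sE_{12}$, with $gs\in\Z$. So $\gamma'=u\gamma(1+sE_{12})$ with $u\in\cN_1$, and $u_{13}=0$ because $\gamma^*_{23}$ is unchanged. The $(1,3)$ entry of the inverse of $\gamma'$ is then $\gamma^*_{13}-s\gamma^*_{23}$. Hence $g's\in\Z$, and so $(g,g')s\in\Z$. The class of $s$ modulo $1$ determines the double coset.
\end{proof}

\section{Analysis of the integrals}

\subsection{Stationary phase analysis for $\cH$}
On the support of $\cH_\Delta$ we use the bounded coordinates
$$
\theta=\left|\frac{\Delta_1\Delta_2}{\delta_1\delta_2}\right|^{1/4},\qquad r=\frac32\log\left|\frac{\delta_2\Delta_1}{\delta_1\Delta_2}\right|.
$$

\begin{lemma}\label{Hlemma}
\begin{enumerate}
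\item Let $\Delta_2\leq c\Delta_1$. Then $\cH_\Delta$ is negligible if $\iota_1=-1$. Otherwise
$$
\cH_\Delta=(\Delta_1/T)^{1/2}\sum_\pm w_\pm(r,\theta)\,e\left(\pm\frac{2(\delta_1+\delta_2)^{3/2}}{\delta_1\delta_2}\right)
$$
with inert $w_\pm$.
\item In all cases $\cH_\Delta$ is a sum of $O(1)$ terms
$$
\Delta_1^{1/2}\int w_0(\tau,r,\theta)\,e\bigl(T\theta(\phi_0(\tau)+\tau r)\bigr)\dd\tau.
$$
Here $w_0$ is inert with bounded support, and $\phi_0$ is real and inert. The function $\Lambda_0=\exp(-\phi_0')$ satisfies $|\Lambda_0'''|+|\Lambda_0''''|\gg1$ on the support.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\delta_1=\iota_1\delta/p$ and $\delta_2=\iota_2\delta p$ with $\delta,p>0$, and put $x_i=\delta^{1/2}\xi_i$. With $p_0=(\Delta_2/\Delta_1)^{1/2}$ we have $e^r=(p/p_0)^3$ and $\delta^{-1/2}=T\theta p_0^{3/2}$. The phase in \eqref{H} is $-\delta^{-1/2}\Psi_0$, where
$$
\Psi_0=\iota_1p(\xi_1+\xi_2)+\iota_2p^{-1}(b_3\xi_1+b_1\xi_2),\qquad\xi_1\xi_2=\iota_1b_2/p+\iota_2p.
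$$

\emph{Critical points.} Suppose first that $\xi_1\xi_2\neq0$. Put $\xi_1=\xi y_1$ and $\xi_2=\pm\xi/y_1$ with $y_1>0$, and let $y_2=y_1(b_3/b_1)^{1/2}$. For each choice of signs, $(b_2,y_1,y_2)$ are coordinates, and
\begin{equation}\label{Psi0}
\Psi_0=\xi\left\{\iota_1p\,(y_1\pm y_1^{-1})+\iota_2p^{-1}b_2^{-1/2}(y_2\pm y_2^{-1})\right\},\qquad\pm\xi^2=\iota_1b_2/p+\iota_2p.
\end{equation}
A critical point needs the upper sign and $y_1=y_2=1$. There
\begin{equation}\label{db}
\partial\Psi_0/\partial b_2=\xi^{-1}(1-b_2^{-3/2}).
\end{equation}
So $b_2=1$, the critical point is non-degenerate, and the critical value is $2\iota_1\iota_2\xi^3$ with $\xi^2=\iota_1/p+\iota_2p$. Put $q=\delta_2/\delta_1=\iota_1\iota_2p^2$ and $\tau_*=\xi(\iota_2p-\iota_1/p)$. Then
\begin{equation}\label{tau}
p\frac{\dd(2\xi^3)}{\dd p}=3\tau_*,\qquad p\frac{\dd\tau_*}{\dd p}=\frac{3+2q+3q^2}{2\xi p^2}\neq0.
\end{equation}
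Hence, for any constant $C$, a critical point of $\Psi_0+C\log p$ in the four variables $(\xi_1,\xi_2,b_1,p)$ is non-degenerate if $\xi_1\xi_2\neq0$.

Now consider such a critical point with $\xi_1\xi_2=0$. The $b_1$-derivative gives $\xi_1=\xi_2=0$, and so $C=0$. The $\xi_i$-derivatives then give $\iota_2=-\iota_1$ and $b_1=b_2=b_3=p=1$. The $(b_1,p)$ block of the Hessian vanishes, and the mixed block is $\iota_1\left(\begin{smallmatrix}1&4\\-1&2\end{smallmatrix}\right)$. So this point is also non-degenerate. It is the point $\xi=0$ of the preceding family.

Using \eqref{tau} repeatedly we find
\begin{align}
\frac{\dd^2(p^3)}{\dd\tau_*^2}&=6\iota_2q^3\,\frac{27+43q+17q^2+9q^3}{(3+2q+3q^2)^3},\nonumber\\
\frac{\dd^3(p^3)}{\dd\tau_*^3}&=24\iota_2\xi p^2q^3\,\frac{243+516q+98q^2-28q^3+3q^4}{(3+2q+3q^2)^5}.\label{third}
\end{align}
The quartic is positive for $q\geq0$, convex for $q\leq0$, and negative at $q=-1$. So its real zeros are simple. Near $\xi=0$ we have $q\approx-1$ and $|\xi|\asymp|\tau_*|$. Thus \eqref{third} has only simple zeros as a function of $\tau_*$. As $p\to0$ it is asymptotic to $-24p^3/\tau_*^3$.

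\emph{The case $\Delta_2\leq c\Delta_1$.} Here $|\xi|\asymp p^{-1/2}$, and \eqref{Psi0} holds on the whole support, with $\pm=\iota_1$. The measure $|\delta_1|^{-1}\dd b_1\dd x_1\dd x_2$ becomes $b_1\dd b_2\,\dd\log y_1\,\dd\log y_2$, and the weight is inert in these variables. Also $y_1\asymp y_2$. The $y_2$-integral has large parameter $T$, and it is negligible unless $\iota_1=1$ and $y_1\asymp1$. We apply Lemma~\ref{sp} to $y_2$, $y_1$ and $b_2$ in turn. By \eqref{Psi0} and \eqref{db} the large parameters are $T$, $\Delta_1^{-1/2}$ and $\Delta_1^{-1/2}$. This proves (1).

By \eqref{tau} the phase in (1) has second derivative $\asymp T$ in $r$. Take the Fourier transform in $r$ at the frequency $T\theta\tau$. It is negligible, and rapidly decaying, unless $|\tau|\asymp1$. By Lemma~\ref{sp} each term becomes $\Delta_1^{1/2}T^{-1}e(T\theta\phi_0(\tau))$ times an inert function. The critical point satisfies
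\begin{equation}\label{Lam0}
\tau=-\iota_1\iota_2p_0^{3/2}\tau_*,\qquad\Lambda_0(\tau)=e^r=(p/p_0)^3.
\end{equation}
So $|\Lambda_0'''|\asymp1$. Fourier inversion, followed by multiplication by a cutoff in $r$, gives (2).

\emph{The case $\Delta_2>c\Delta_1$.} Here $p\asymp1$ and $\xi_1\xi_2\ll1$. If $\max|\xi_i|$ exceeds a large constant, the $b_1$-derivative of the phase is $\gg T\max|\xi_i|$, and the contribution is negligible. On the remaining bounded region the weight is inert, since $K\delta^{1/2}\ll1$. The Fourier transform in $r$ is now a four dimensional integral with large parameter $T$. It decays rapidly for large $|\tau|$. For bounded $\tau$ all its critical points are non-degenerate, as we have seen. By compactness, a partition of unity and Lemma~\ref{sp}, it is a sum of $O(1)$ terms $T^{-2}e(T\theta\phi_0(\tau))$ with inert weights, and \eqref{Lam0} holds again. Since $T^{-1}\asymp\Delta_1^{1/2}$ and the zeros of \eqref{third} are simple, (2) follows.
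\end{proof}

\subsection{Integrals over $n$ and $m$}
We first dispose of the case $T>ct$. Since $\Delta_2\gg1/N$, we then have $\Delta_1/\Delta_2=T^2\Delta_2\gg t^{1/2-\varepsilon}$. So Lemma~\ref{Hlemma}(1) applies. Its phase is $\pm2(D_1m)^{1/2}/D_2$, plus an inert function multiplied by $\Delta_1^{-1/2}\ll N^{1/2}$.

If $a_2\neq0$, the term $ma_2/D_2$ has size $\gg|a_2|KT$, and the $m$-integral is negligible. The $n$-integral is negligible unless $|a_1|\asymp A_1$. In both cases the decay in $a_i$ is rapid. In the remaining terms apply Lemma~\ref{sp} in $n$, and then the second derivative test in $\log m$. This gives
$$
\mathfrak I(\gamma)\ll N^2(tT)^{-1/2}(\Delta_1/T)^{1/2}.
$$
As $a_2=0$, Lemma~\ref{cosets}(1) shows that $g=|D_2|$ divides $a_1$ and $D_1$. So there are $O(A_1N\Delta_1)$ double cosets for each $D_2$. Therefore
$$
\cO_\Delta\ll NA_1t^{-1/2}\Delta_1^{1/2}T^{-1}\ll Nt^{-1/2}\Delta_1^{3/2}\ll t^{1+\varepsilon}K^{-3}\ll1.
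$$

From now on $T\leq ct$. To lighten the notation we take $\iota_1=\iota_2=1$. For the other signs one only has to write $|a_i|$ where $a_i$ denotes a size. For real $\kappa,\nu$ define a measure on $\R$ by
$$
\fm(\kappa,\nu)=(XT)^{-1/2}\sum_{\substack{x\in\kappa+\Z\\X/4\leq x\leq4X}}x^{-it}e(\nu x)\,\boldsymbol\delta_{\log(x/X)},
$$
where $\boldsymbol\delta_s$ is the unit mass at $s$. Changing $\nu$ by an integer multiplies $\fm$ by a constant of modulus one. Below, norms and adjoints refer to $L^2(\R)$, and its inner product is extended to pairings of a continuous function with a measure.

\begin{lemma}\label{reduction}
The sum $\cO_\Delta$ is bounded by $O(1)$ expressions $\sigma\E_{\ba}\Sigma(\ba)$. Here $\ba=(a_1,a_2)$ runs over the integers with $a_i\asymp A_i$, and
$$
\Sigma(\ba)=\sum_{g,g'}\frac{(g,g')}{a_1a_2}\sum_{\cE_1\times\cE_2}\left|\left\langle\cU\,\fm\left(\frac{u_1}{a_1},\frac{v_2}{a_2}\right),\ \fm\left(\frac{u_2}{a_2},\frac{v_1}{a_1}\right)\right\rangle\right|.
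$$
The operator $\cU$ depends only on $\ba$, and has kernel
\begin{equation}\label{U}
\cU(s',s)=e\left(\frac{a_2e^{s'-s}}{a_1^2}-\frac{a_1e^{s-s'}}{a_2^2}\right)T\int w(\tau,s,s')\,e\bigl(T\phi(\tau)+T\tau(s'-s)\bigr)\dd\tau.
\end{equation}
The functions $w$ and $\phi$ are inert, also in $\ba$ regarded as a real variable, and $\phi$ is real. The weight $w$ is supported where $\tau\ll1$ and $e^s,e^{s'}\in[\frac12,3]$. On its support $\Lambda=\exp(-\phi')$ satisfies $|\Lambda'''|+|\Lambda''''|\gg1$.
\end{lemma}

\begin{proof}
Insert Lemma~\ref{Hlemma}(2) in $\mathfrak I(\gamma)$, and replace $\tau$ by $\tau/\theta$. By integration by parts, the total contribution is negligible unless $a_1a_2\neq0$ and $x_i=D_i/a_i$ lies in $[X/2,3X]$. In that case $a_i\asymp A_i$. Put $n=tx_1z_1/2\pi$ and $m=tx_2z_2/2\pi$. The phase is the sum of $(t/2\pi+T\tau)\log(x_2/x_1)$ and
$$
\frac t{2\pi}(z_1-\log z_1-z_2+\log z_2)+T\left(\theta\phi_0\left(\frac\tau\theta\right)+\frac{3\tau}2\log\frac{a_2A_1}{a_1A_2}+\frac\tau2\log\frac{z_1}{z_2}\right),
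$$
where $\theta^4=A_1A_2z_1z_2/(4\pi^2a_1a_2)$. The displayed expression does not involve $x_1,x_2$. It has a unique non-degenerate critical point $z_i=1+O(T/t)$. Call the critical value $T\phi(\tau)$. Up to $O(T/t)$ in every derivative, $\phi$ is the second bracket evaluated at $z_1=z_2=1$. This gives the condition on $\Lambda$ if $c$ is small enough.

Lemma~\ref{sp} now evaluates $\mathfrak I(\gamma)$. With \eqref{recip}, the term of \eqref{poisson} belonging to $\gamma$, including the factor $1/N$, becomes
$$
\frac{\Delta_1^{1/2}}{A_1A_2}\cdot\frac1{XT}\,e\left(\frac{\gamma_{22}}{a_1}-\frac{\gamma^*_{22}}{a_2}\right)\left(\frac{x_2}{x_1}\right)^{it}\cU\left(\log\frac{x_2}X,\log\frac{x_1}X\right).
$$
Summing over an orbit of $\Z^2$ gives $\Delta_1^{1/2}(A_1A_2)^{-1}$ times the inner product in the statement, up to a factor of modulus one. It remains to use Lemma~\ref{cosets}(2) and $\sigma=\Delta_1^{1/2}A_1A_2$.
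\end{proof}

\section{Application of Cauchy inequality - I}

\subsection{A first bound}
For an interval $I$, let $\Pi_I$ be the Fourier projection onto the frequencies in $TI$. For every integer $q\geq1$,
\begin{equation}\label{mv}
\sum_{v\bmod q}\left\|\Pi_I\fm(\kappa,v/q)\right\|^2\ll q\left(|I|+\frac X{qT}\right).
\end{equation}
Indeed, orthogonality in $v$ splits the points $x$ into progressions modulo $q$. In each progression the numbers $\log x$ are $\gg q/X$ apart, and the mean value theorem of Montgomery and Vaughan \cite{MV} applies. For $q=a_1$ or $a_2$ we have $X/qT\ll t^\varepsilon A_1^{-1/2}$.

Suppose that $w$ has been multiplied by a bounded function of $(\tau,\ba)$ which, for each $\ba$, is supported in an interval of length $O(\eta)$. The first factor in \eqref{U} is a $(1+A_1/A_2^2)$-inert function of $s'-s$. After a cutoff its Fourier transform has $L^1$ norm $O(1+A_1^{1/2}/A_2)$, by Cauchy and Plancherel. Expand this factor, and the dependence of $w$ on $s,s'$, in Fourier integrals. This writes $\cU$ as a superposition of bounded Fourier multipliers supported on intervals of length $O(\eta T)$, composed with frequency translations.

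Now apply the Cauchy inequality, \eqref{mv} and Lemma~\ref{cosets}(2). The multiplicities give a factor $(g,g')f/g\leq f$, and $\E_{\ba}f\ll t^\varepsilon$. Hence
\begin{equation}\label{first}
\E_{\ba}\Sigma(\ba)\ll t^\varepsilon\bigl(1+A_1^{1/2}/A_2\bigr)\bigl(\eta+A_1^{-1/2}\bigr).
\end{equation}

If $A_1\geq A_2^2$, then \eqref{first} with $\eta=1$ gives $\cO_\Delta\ll t^{\varepsilon-1/2}A_1^2\ll1$. So we may assume that $A_1<A_2^2$, and absorb the first factor of \eqref{U} into $w$. The same expansion then shows that $\|\cU\|\ll1$. By \eqref{first} we may also assume that $\sigma\geq1$.

After a partition of unity in $(\tau,\ba)$ with $O(1)$ terms, either $|\Lambda'''|\gg1$ or $|\Lambda''''|\gg1$ on a box around the support. In the second case we make a further smooth dyadic partition according to the size and sign of $\Lambda'''$. The part where $\Lambda'''\ll1/\sigma$ satisfies \eqref{goal} by \eqref{first}, since $\sigma A_1^{-1/2}\ll1$.

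We are left with $O(\log t)$ operators of the following kind. There is a number $\eta$ with $1/\sigma\leq\eta\ll1$. The weight $w$ is an inert function times an $\eta^{-1}$-inert function of $(\tau,\ba)$. For each $\ba$ there is an interval $I$ of length $O(\eta)$ which contains the $c\eta$-neighbourhood of the $\tau$-support, and
\begin{equation}\label{eta}
|\Lambda'''|\asymp\eta\quad\text{on }I.
\end{equation}
Put $\Pi=\Pi_I$ and $\varsigma=\eta\sigma\geq1$. It remains to prove that
\begin{equation}\label{goal2}
\E_{\ba}\Sigma(\ba)\ll t^\varepsilon\eta/\varsigma.
\end{equation}

\subsection{Differencing in the frequencies}
Let $\cM_\beta$ denote multiplication by $e(\beta Te^s)$. Then
\begin{equation}\label{shift}
\cM_\beta\,\fm(\kappa,\nu)=\fm(\kappa,\nu+\beta T/X).
\end{equation}
Call a function \emph{admissible} if it is the image under $\cU$ or $\cU^*$ of a measure of total variation $t^{O(1)}$. Let $F$ be admissible and $|\beta|\leq t^{-c}\eta$. Integration by parts in \eqref{U} shows that the Fourier transform of $\cM_\beta F$ is negligible and rapidly decaying outside $TI$. So we may replace $\fm$ by $\Pi\fm$ in $\langle\cM_\beta F,\fm\rangle$. For the same reason $\|\cU\fm\|\ll\|\Pi\fm\|$, up to a negligible error.

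\begin{lemma}\label{vdc}
Let $q,H\geq1$ be integers with $HX/qT\leq t^{-c}\eta$. For any $t^{O(1)}$ admissible functions $F_i$ and integers $v_i$,
$$
\Bigl(\sum_i\left|\langle F_i,\fm(\kappa,v_i/q)\rangle\right|\Bigr)^2\ll\frac{\eta q}H\sum_{|j|<H}\ \sum_{\substack{i,i'\\v_{i'}\equiv v_i+j\bmod q}}\left|\langle\cM_{jX/qT}F_i,F_{i'}\rangle\right|.
$$
\end{lemma}

\begin{proof}
By \eqref{shift}, the $i$-th inner product equals $\langle\cM_{hX/qT}F_i,\fm(\kappa,(v_i+h)/q)\rangle$ for every $h$. Average over $1\leq h\leq H$. For suitable $z_{i,h}$ of modulus one, the sum on the left is
$$
\frac1H\sum_{v\bmod q}\Bigl\langle\sum_{v_i+h\equiv v}z_{i,h}\cM_{hX/qT}F_i,\ \Pi\fm(\kappa,v/q)\Bigr\rangle.
$$
Apply the Cauchy inequality and \eqref{mv}, and expand the square.
\end{proof}

Let $H_1,H_2\geq1$ be integers with
\begin{equation}\label{Hcond}
H_1\gg t^{-\varepsilon}\varsigma^2,\qquad H_2\gg t^{-\varepsilon}\varsigma^4,\qquad H_iX/A_iT\leq t^{-c}\eta.
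\end{equation}
For $|j_i|<H_i$ put $\beta_i=j_iX/a_iT$, and define
$$
\mathcal W=\cU^*\cM_{\beta_1}\cU,\qquad\mathcal C=\cM_{-\beta_2}\mathcal W^*\cM_{\beta_2}\mathcal W,\qquad Q(\kappa,\nu)=\langle\mathcal C\,\fm(\kappa,\nu),\fm(\kappa,\nu)\rangle.
$$
Call $j_1$ \emph{large} if $H_1\varsigma^{-2}<|j_1|<H_1$, and $j_2$ \emph{large} if $H_2\varsigma^{-4}<|j_2|<H_2$. Let
$$
\mathfrak Q(\ba)=\frac1{\eta H_1H_2}\sum_{j_1,j_2\ \mathrm{large}}\ \E_{u\bmod a_1}\ \E_{v\bmod a_2}\left|Q\left(\frac u{a_1},\frac v{a_2}\right)\right|.
$$

\begin{lemma}\label{twice}
We have $\E_{\ba}\Sigma(\ba)\ll t^\varepsilon\eta\bigl\{\varsigma^{-1}+(\E_{\ba}\mathfrak Q(\ba))^{1/4}\bigr\}$.
\end{lemma}

\begin{proof}
Fix $\ba,g,g'$, and write the sum over $\cE_1\times\cE_2$ in Lemma~\ref{reduction} as $\eta a_1a_2S$. For each element of $\cE_2$, apply Lemma~\ref{vdc} with $q=a_1$ and $H=H_1$ to the sum over $\cE_1$. Only multiples $j_1$ of $g'$ occur. For given $j_1$, each element of $\cE_1$ has at most $f/g$ partners. Now apply the Cauchy inequality over $\cE_2$. The resulting inner products do not involve $u_2$, and each $v_2$ occurs at most $f/g$ times. So
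\begin{equation}\label{step1}
S^2\ll\Bigl(\frac fg\Bigr)^2\frac1{H_1a_1}\sum_{\substack{|j_1|<H_1\\g'\mid j_1}}\ \sum_{(u_1,v_1)\in\cE_1}Y(j_1,u_1),
\end{equation}
where
$$
Y(j_1,u)=\max_{u'}\frac1{\eta a_2}\sum_{v\bmod a_2}\left|\left\langle\mathcal W\,\fm\left(\frac u{a_1},\frac v{a_2}\right),\ \fm\left(\frac{u'}{a_1},\frac v{a_2}\right)\right\rangle\right|.
$$
By \eqref{mv} we have $Y\ll1$. So the $j_1$ which are not large contribute $O(t^\varepsilon(f/g)^2\varsigma^{-2})$.

Next apply Lemma~\ref{vdc} to the sum over $v$, with $q=a_2$ and $H=H_2$. By \eqref{shift} the inner products which arise are $|Q(u/a_1,v/a_2)|$. Their average over $v$ is $O(\eta)$ by \eqref{mv}, and we use this when $j_2$ is not large. Thus
$$
Y(j_1,u)^2\ll t^\varepsilon\varsigma^{-4}+\frac1{\eta H_2}\sum_{j_2\ \mathrm{large}}\E_{v}\left|Q\left(\frac u{a_1},\frac v{a_2}\right)\right|.
$$
In \eqref{step1} there are $O(H_1/g')$ large $j_1$, and each $u_1$ occurs at most $f/g'$ times. So the Cauchy inequality gives
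$$
(g,g')S\ll t^\varepsilon f\varsigma^{-1}+\mathfrak w\,\mathfrak Q(\ba)^{1/4},\qquad\mathfrak w=(g,g')\frac fg\cdot\frac{f^{1/4}}{g'^{1/2}}.
$$

Let $f_2^2$ be the largest square dividing $f$. Let a prime divide $f,g,g'$ to the exact powers $k,i,i'$, so that $k\leq i+i'$. Its exponent in $\mathfrak w$ is at most
$$
\min\{k,2i'\}+k/4-i'/2\leq3k/4+\lfloor k/2\rfloor/2.
$$
Hence $\mathfrak w^{4/3}\leq ff_2^{2/3}$. The proportion of $\ba$ with a given $f$ is $O(f^{-2})$, so $\E_{\ba}ff_2^{2/3}\ll t^\varepsilon$. There are $O(t^\varepsilon)$ pairs $g,g'$ for each $\ba$, and H\"older's inequality finishes the proof.
\end{proof}

\section{Application of Poisson summation and Cauchy inequality - II}

\subsection{The kernel of the commutator}
Fix non-zero $j_1,j_2$ with $|j_i|<H_i$, and put
$$
\beta=\frac{|j_1j_2|X^2}{A_1A_2T^2}\asymp|\beta_1\beta_2|,\qquad\Theta=\beta T.
$$
We assume that
\begin{equation}\label{Theta}
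t^c\eta^{-3}\leq\Theta\leq t^{1/3}.
\end{equation}

\begin{lemma}\label{kernel}
Let $\zeta=(s'-s)/\beta$ and $p=(\zeta,s',a_1/A_1,a_2/A_2)$. The kernel of $\mathcal C$ is
$$
\mathcal C(s',s)=T(\Theta\eta)^{-1/2}w_1(p)\,e(\Theta\Phi_1(p)),
$$
where $w_1$ is $\eta^{-2}$-inert with bounded support. The function $\Phi_1$ is real. Within a distance $c\eta^2$ of that support, its derivatives of order $k\geq1$ are $O_k(\eta^{2-2k})$.
\end{lemma}

\begin{proof}
We may extend $\phi$ to an inert function of $\tau\in\R$. The kernel is $T^4$ times an integral over $\tau,\tau_2,\tau_3,\tau_4,s_1,s_2,s_3$, with an $\eta^{-1}$-inert weight. Its phase is $T$ times
\begin{multline*}
\phi(\tau)+\tau(s_1-s)+\beta_1e^{s_1}-\phi(\tau_2)-\tau_2(s_1-s_2)+\beta_2e^{s_2}\\
+\phi(\tau_3)+\tau_3(s_3-s_2)-\beta_1e^{s_3}-\phi(\tau_4)-\tau_4(s_3-s')-\beta_2e^{s'}.
\end{multline*}
Keep $\tau$ fixed. The critical point in the other six variables is given by
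\begin{gather*}
\tau_2=\tau+\beta_1e^{s_1},\qquad\tau_3=\tau_2+\beta_2e^{s_2},\qquad\tau_4=\tau_3-\beta_1e^{s_3},\\
s_1=s_2-\phi'(\tau_2),\qquad s_3=s_2-\phi'(\tau_3)=s'-\phi'(\tau_4).
\end{gather*}
For $\beta_1=\beta_2=0$ this system is triangular, and the gradient map has a Lipschitz inverse. As the $\beta_i$ are small, Lemma~\ref{sp}(2) applies. Write the critical value as $\tau(s'-s)+\Phi$, where $\Phi$ is inert in $\tau,s',\beta_1,\beta_2,\ba$.

If $\beta_1=0$, then $\tau_2=\tau$, $\tau_3=\tau_4$ and $s_2=s'$. If $\beta_2=0$, then $\tau_2=\tau_3$, $s_1=s_3$ and $\tau_4=\tau$. In both cases $\Phi=0$. Moreover, at $\beta_1=0$,
$$
\partial\Phi/\partial\beta_1=e^{s_1}-e^{s_3}=e^{s'}\bigl(\Lambda(\tau)-\Lambda(\tau+\beta_2e^{s'})\bigr).
$$
By Taylor's formula,
$$
\Phi=\beta_1\beta_2\bigl(-e^{2s'}\Lambda'(\tau)+O(|\beta_1|+|\beta_2|)\bigr),
$$
and this may be differentiated in $\tau$, $s'$ and $\ba$. Therefore
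$$
\mathcal C(s',s)=T\int w_2(\tau,p)\,e(\Theta\Phi_2(\tau,p))\dd\tau,\qquad\Phi_2=\tau\zeta+\Phi/\beta.
$$
Here $w_2$ is $\eta^{-1}$-inert and vanishes off the $\tau$-support of $w$, and $\Phi/\beta$ is inert. By \eqref{eta} and \eqref{Hcond} we have $|\partial_\tau^2\Phi_2|\asymp\eta$ on $I$.

Take a point $p_0$. Suppose that $\partial_\tau\Phi_2(\cdot,p_0)$ has no zero within $c\eta$ of the support. Then it is $\gg\eta^2$ on the support, and the integral is negligible by \eqref{Theta}; to see this, rescale $\tau$ by $\eta$ and integrate by parts. Otherwise let $\tau_0$ be the zero; in particular $\zeta\ll1$. Put $\tau=\tau_0+\eta\tau'$ and $p=p_0+\eta^2p'$, with $|p'|\leq c$. The function
$$
\eta^{-3}\bigl(\Phi_2(\tau,p)-\Phi_2(\tau_0,p)\bigr)
$$
is inert in $(\tau',p')$, and its second derivative in $\tau'$ has size one. Apply Lemma~\ref{sp}(2) with $Y=\Theta\eta^3$. This gives the assertion, with $\Phi_1$ the critical value of $\Phi_2$. The terms of the expansion do not depend on the choice of $p_0$.
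\end{proof}

\subsection{Bounding the average of $Q$}

\begin{lemma}\label{Qbound}
Assume \eqref{Theta}, and let $B\gg\beta$ and $1\leq d\leq A_2^{1/2}$. Put $R=\eta^{-2}(1+BT/d)$ and
$$
E(x)=\min\{1,R/x\}^{1/2}\bigl(x^{-1/2}+A_2^{-1}\bigr)+dA_2^{-2}.
$$
Then
$$
\E_{\ba}\E_{u,v}\left|Q\left(\frac u{a_1},\frac v{a_2}\right)\right|\ll\frac{t^\varepsilon}{\eta^{1/2}}\left\{\Theta^{-1/2}+B\Bigl(\frac tT\Bigr)^{1/2}\bigl(E(BX)E(Bt/X)\bigr)^{1/2}\right\}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{kernel},
\begin{equation}\label{Qsum}
(\Theta\eta)^{1/2}Q(\kappa,\nu)=\frac1X\sum_{l\ll\beta X}e(-l\nu)\sum_{x\in\kappa+\Z}\Bigl(1-\frac lx\Bigr)^{-it}w_1(p)e(\Theta\Phi_1(p)).
\end{equation}
Here $l\in\Z$, $s'=\log(x/X)$ and $\zeta=-\beta^{-1}\log(1-l/x)$. The term $l=0$ is $O(1)$. Split the other terms smoothly into dyadic blocks $|l|\asymp L$, with $1\ll L\ll\beta X$. On each block $p$ is an inert function of $l$ and $x$, and $w_1e(\Theta\Phi_1)$ is $\Theta$-inert. Put
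$$
Y=tL/X,\qquad M=Y/X.
$$
Note that $Y\gg t^{1/2-\varepsilon}\geq t^c\Theta$.

Apply Poisson summation in $x$. The frequency $n$ carries the factor $e(n\kappa)$, and the phase of its integral is
$$
-\frac t{2\pi}\log\Bigl(1-\frac lx\Bigr)-nx.
$$
This phase does not depend on $\ba$, $\kappa$ or $\nu$. Its second derivative in $x/X$ has size $Y$. The contribution is negligible unless $|n|\asymp M$ and $ln<0$, and then there is one critical point $x_0(l,n)\asymp X$.

Suppose that $Y\leq t^\varepsilon\Theta^2$. By Lemma~\ref{sp}(1) each integral can be restricted to $|x-x_0|\ll t^\varepsilon X\Theta/Y$. So the sum over $x$ is $O(t^\varepsilon\Theta)$. The block contributes $O(t^\varepsilon L\Theta/X)=O(t^{\varepsilon-1}\Theta^3)=O(t^\varepsilon)$ to \eqref{Qsum}.

For the other blocks we use Lemma~\ref{sp}(2). The contribution to \eqref{Qsum} is
\begin{equation}\label{block}
Y^{-1/2}\sum_{|l|\asymp L}\ \sum_{|n|\asymp M}z(l,n)\,e(n\kappa-l\nu)\,G_{\ba}(l,n).
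\end{equation}
Here $|z(l,n)|=1$, and $z$ is independent of $\ba,\kappa,\nu$. The function $G_{\ba}$ is an $\eta^{-2}$-inert weight times $e(\Theta\Phi_1)$, evaluated at $x=x_0$.

Divide the range of each $a_i$ into intervals of length $\asymp A_i/d$. Let $\ba,\ba'$ lie in the same box. On the common support of $G_{\ba}$ and $G_{\ba'}$, the two functions $\Phi_1$ differ by a function whose derivatives of order $k\geq1$ in $(l/L,n/M)$ are $O(\eta^{-2k}/d)$. This follows from Lemma~\ref{kernel}, by the mean value theorem if $d^{-1}\leq c\eta^2$ and trivially otherwise. Hence $G=G_{\ba}\overline{G_{\ba'}}$ is $R$-inert. So
$$
\widehat G(\kappa,\nu)=\sum_{l,n}G(l,n)e(n\kappa-l\nu)
$$
is negligible unless $\kappa$ and $\nu$ are within $t^\varepsilon R/M$ and $t^\varepsilon R/L$ of integers.

Now average the absolute value of the double sum in \eqref{block} over $\ba$ in one box, over $\kappa=u/a_1$, and over $\nu=v/a_2$. Replace the absolute values by factors of modulus one, move the sum over $l,n$ outside, and apply the Cauchy inequality to it. This removes $z(l,n)$. The square of the average is
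\begin{equation}\label{last}
\ll LM\ \E_{\ba,\ba'}\ \E_{u,v,u',v'}\left|\widehat G\left(\frac u{a_1}-\frac{u'}{a_1'},\ \frac v{a_2}-\frac{v'}{a_2'}\right)\right|.
\end{equation}
Let $q_i$ be the least common multiple of $a_i$ and $a_i'$. The argument of $\widehat G$ is uniformly distributed on the grid $(q_1^{-1}\Z/\Z)\times(q_2^{-1}\Z/\Z)$. By orthogonality, the mean of $|\widehat G|^2$ on the grid is
$$
\ll L^2M^2(L^{-1}+q_2^{-1})(M^{-1}+q_1^{-1}).
$$
The proportion of the grid on which $\widehat G$ is not negligible is
$$
\ll t^\varepsilon\bigl(\min\{1,R/L\}+q_2^{-1}\bigr)\bigl(\min\{1,R/M\}+q_1^{-1}\bigr).
$$
So the mean of $|\widehat G|$ is $\ll t^\varepsilon LM\,E_{q_2}(L)E_{q_1}(M)$, where
$$
E_q(x)=\min\{1,R/x\}^{1/2}(x^{-1/2}+q^{-1/2})+q^{-1}.
$$
We have $q_i^{-1}\asymp(a_i,a_i')A_i^{-2}$. Treating $a_i'=a_i$ separately, we find that the averages over $a_i'$ in the box satisfy
$$
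\E q_i^{-1}\ll t^\varepsilon dA_i^{-2},\qquad\E q_i^{-1/2}\ll t^\varepsilon A_i^{-1}+dA_i^{-3/2}\ll t^\varepsilon A_i^{-1}.
$$
Hence \eqref{last} is $\ll t^\varepsilon L^2M^2E(L)E(M)$. The average of the absolute value of \eqref{block} is therefore
$$
\ll t^\varepsilon(LM/Y)^{1/2}\bigl(LE(L)\cdot ME(M)\bigr)^{1/2}.
$$
Here $LM/Y=L/X\ll\beta$, $L\ll BX$ and $M\ll Bt/X$. As $xE(x)$ is increasing and $\Theta=\beta T$, the lemma follows.
\end{proof}

\subsection{Choice of the parameters}
Put $P=t^{1/91}$, so that $A=P^{19}$. Define
$$
\omega=\frac{P^2}\varsigma=\frac1\eta\Bigl(\frac A{A_1}\Bigr)^{3/2}\frac A{A_2},\qquad\rho=\max\{1,t^{1/2}/X\},\qquad Z=\min\{\rho,A\}^{2/3}.
$$
The case described in the introduction is $\omega=\rho=Z=1$. From \eqref{params} and $N\geq P^{108}$ we get
$$
1\ll\frac A{\eta A_2}\ll\omega\leq P^2,\qquad P^{36}\ll T\ll P^{36}\frac A{A_2},\qquad\rho\ll A^{3/2},\qquad Z\leq P^{13}.
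$$
In the rest of the proof we suppress factors $t^\varepsilon$. Take
$$
B_1=\frac{P^4}{(ZA)^{1/2}},\qquad B_2=\frac{P^8}{\omega(ZA)^{1/2}},\qquad B=B_1B_2=\frac{P^{-7}}{Z\omega},
$$
and $H_i=\lceil B_iA_iT/X\rceil$. Since $A_iT/X\gg\rho(A/\omega)^{1/2}$, we have
$$
B_1A_1T/X\gg P^4\omega^{-1/2},\qquad B_2A_2T/X\gg P^8\omega^{-3/2}.
$$
Also $B_i\ll P^{-3/2}\eta$. So \eqref{Hcond} holds. For large $j_1,j_2$ we have $B\varsigma^{-6}\ll\beta\ll B$, and hence $P^4\omega^5\ll\Theta\ll P^{29}$. So \eqref{Theta} holds as well.

By Lemma~\ref{twice}, the bound \eqref{goal2} follows from $\E_{\ba}\mathfrak Q(\ba)\ll\varsigma^{-4}$. Now $\eta\varsigma^{-4}\gg\omega^3P^{-8}$. So it is enough to show that the bound in Lemma~\ref{Qbound}, summed over large $j_1,j_2$ and divided by $H_1H_2$, is $O(\omega^3P^{-8})$.

We have $BT\gg P^{16}/\omega$. The first term of that bound therefore contributes
$$
\ll(\eta BT)^{-1/2}\ll\omega P^{-8}.
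$$
For the second term put $L=BX$ and $M=Bt/X$. Then
$$
L\gg\frac{A^2}{Z\omega\rho},\qquad M\gg\frac{A^2\rho}{Z\omega}.
$$
Since $BT\gg d$, we also have
$$
\frac RL\ll\frac{A^{1/2}\rho}{\eta^2A_2d},\qquad\frac RM\ll\frac{A^{1/2}}{\eta^2A_2d\rho}.
$$

If $\rho\leq A$, we take $d=A_2^{1/2}$. Then $R/L\ll\omega^2\rho/A$ and $R/M\ll\omega^2/(\rho A)$. Hence
$$
E(L)\ll\omega^2\rho Z^{1/2}A^{-3/2}=\omega^2Z^2A^{-3/2},\qquad E(M)\ll\omega^2A^{-3/2}.
$$
If $\rho>A$, we take $d=1$. Using $\min\{1,R/L\}\leq1$ and $\rho\ll A^{3/2}$, we get
$$
E(L)\ll\omega(Z\rho)^{1/2}A^{-1},\qquad E(M)\ll\omega^2\rho^{-1/2}A^{-5/4};
$$
here $Z^{3/2}=A$. In both cases $E(L)E(M)\ll\omega^4Z^2A^{-3}$. So the second term is
$$
\ll\omega^{1/2}\cdot\frac{P^{-7}}{Z\omega}\cdot P^{55/2}\cdot\omega^2ZP^{-57/2}=\omega^{3/2}P^{-8}.
$$
This proves \eqref{goal2}, and with it \eqref{goal}. Summing over $\Delta$ gives $\cO\ll t^\varepsilon$, and Proposition~\ref{prop} follows from Lemma~\ref{unfold}.

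\end{document}
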